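\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\End}{End}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\title[Maximal left ideals of Banach algebras]{Banach algebras in which every maximal left ideal is finitely generated}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Dales and \.Zelazko conjectured that a unital complex Banach algebra is
finite-dimensional if all its maximal left ideals are finitely
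generated. We disprove this conjecture. We construct an
infinite-dimensional local Banach algebra whose radical has two
generators, both as a left and as a right ideal. We also give a
primitive counterexample, and a semisimple counterexample whose simple
modules are all finite-dimensional. All three are norm-closed algebras
of Hilbert space operators.

The radical of the local example contains a pair of elements with
positive joint spectral radius, and its projective tensor square is not
radical. This answers two questions about radical Banach algebras
negatively.

The algebraic input is a graded nil algebra in which the orders of
powers grow faster than linearly, uniformly in the element. We obtain it
by repeatedly imposing linear conditions on blocks of letters in a free
algebra.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Dales--\.Zelazko conjecture}

A left Noetherian Banach algebra is finite-dimensional, by a theorem of
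Sinclair and Tullo \cite{SinT}. For a commutative Banach algebra it is
enough to assume that the maximal ideals are finitely generated
\cite{FT}. This paper concerns the same weakening of the hypothesis for
noncommutative algebras.

All Banach algebras below are complex. Finite generation is meant
algebraically: a left ideal of a unital algebra $A$ is \emph{finitely
generated} if it equals $Aa_1+\dots+Aa_g$ for some $a_i\in A$, with no
closure taken.

\begin{question}\label{qu:DZ}
Let $A$ be a unital Banach algebra in which every maximal left ideal is
finitely generated. Is $A$ finite-dimensional?
\end{question}

Dales and \.Zelazko \cite{DZ} conjectured that the answer is yes.
Besides the commutative case, their conjecture has been proved for
$C^*$-algebras \cite{BK}, for the algebras of all bounded operators on
many Banach spaces \cite{DKKKL}, and for large classes of algebras on
groups and semigroups \cite{White}. Our first result shows that it is
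false in general. A unital algebra is \emph{local} if its nonunits form
an ideal. This ideal is then the only maximal left ideal and the only
maximal right ideal.

\begin{mainthm}\label{thm:local}
There is an infinite-dimensional local Banach algebra $A$ whose maximal
ideal $\fm$ satisfies
\[
 \fm=Aa+Ab=aA+bA
\]
for two elements $a,b\in\fm$. It is a norm-closed unital algebra of
operators on a separable Hilbert space.
\end{mainthm}

Two is the least possible number of generators
(Remark~\ref{rem:necessary}). The conjecture cannot be repaired by
assuming that the Jacobson radical vanishes.

\begin{mainthm}\label{thm:semisimple}
There are infinite-dimensional norm-closed unital algebras $P$ and $Q$
of operators on a separable Hilbert space with the following properties.
\begin{enumerate}
\item $P$ is primitive, and every maximal left or right ideal of $P$ is
generated by at most three elements.
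\item $Q$ is a subdirect product of full matrix algebras, and every
maximal left or right ideal of $Q$ has finite codimension and is
generated by at most two elements.
\end{enumerate}
\end{mainthm}

We do not know whether there is a simple counterexample.

\subsection{Radical Banach algebras}

Write $r(f)$ for the spectral radius of an element of a Banach algebra.
The algebra is \emph{radical} if all its elements are quasinilpotent,
that is, have spectral radius zero. The \emph{joint spectral radius}
\cite{RS} of a bounded subset $S$ is
\[
 r(S)=\lim_{n\to\infty}\ \sup\{\|s_1\cdots s_n\|^{1/n}:s_i\in S\}.
\]
The following two questions belong to the theory of joint spectral radii
and topological radicals developed by Shulman and Turovskii; see
\cite{ST00,ST05}.

\begin{question}\label{qu:jsr}
Does every finite subset of a radical Banach algebra have joint spectral
radius zero?
\end{question}

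\begin{question}\label{qu:tensor}
Is the projective tensor product of a radical Banach algebra with
another Banach algebra always radical?
\end{question}

Question~\ref{qu:jsr} has a positive answer for commutative algebras and
for algebras of compact operators; see \cite{ST00}. The ideal $\fm$ of
Theorem~\ref{thm:local} answers both questions negatively.

\begin{mainthm}\label{thm:radical}
There are a norm-closed algebra $\fm$ of quasinilpotent operators on a
separable Hilbert space $H$ and elements $a,b\in\fm$ such that:
\begin{enumerate}
\item $r(\{a,b\})\ge1/\sqrt2$;
\item $a\otimes a+b\otimes b$ has spectral radius at least $1$, both in
the projective tensor product $\fm\mathbin{\widehat\otimes}\fm$ and as
an operator on $H\otimes H$.
\end{enumerate}
\end{mainthm}

\subsection{Graded nil algebras}

For a graded algebra $B=\bigoplus_{n\ge0}B_n$, put
$B_{>d}=\bigoplus_{n>d}B_n$ and $B_+=B_{>0}$. It is natural to look for
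the algebra of Theorem~\ref{thm:local} among completions of finitely
generated nil algebras, such as those of Golod \cite{Golod}. However, a
completion of a nil algebra need not be radical; it can even be
semisimple \cite{Dixon}. We use a stronger condition, which does survive
a suitable completion.

\begin{mainthm}\label{thm:nil}
Over every field $k$, the free algebra $k\langle x,y\rangle$ has a
graded quotient $B$ such that $B_n\ne0$ for all $n$, and for every
integer $K\ge1$ there is an integer $N\ge1$ with
\[
 f^N\in B_{>KN}\qquad\text{for all }f\in B_+.
\]
\end{mainthm}

If $f\in B_+$ has degree at most $K$, then $f^N=0$, so $B_+$ is nil.
What matters for us is that the displayed condition also applies to
elements of arbitrarily large degree, and hence to infinite series.

\subsection{Related work and organization}

Related to our work is Cimpri\v c's treatment of maximal left ideals in
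free algebras \cite[Section~5]{Cimpric}. There, finite generation of a
maximal left ideal is equivalent to finite codimension
\cite[Proposition~5.5]{Cimpric}. Simple modules are produced by cutting
a module off at a finite degree and completing the partially defined
multiplication operators, which freeness allows one to do arbitrarily
\cite[Lemmas~5.6 and~5.7]{Cimpric}. Completions with values in a second copy of the free algebra give
another description of the ideals used for Theorem~\ref{thm:nil}. Completions with scalar values give the simple
modules in Theorem~\ref{thm:semisimple}(2). The rank-one operator that
forces irreducibility in \cite[Lemma~5.7]{Cimpric} gives
Theorem~\ref{thm:semisimple}(1).

The ideals used for Theorem~\ref{thm:nil} are defined by linear conditions
on consecutive blocks of letters. This way of constructing nil algebras
is due to Smoktunowicz \cite{Smok} and Lenagan--Smoktunowicz \cite{LS},
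and counting the coefficients of a generic power goes back to Golod
\cite{Golod}. We add an estimate for powers that places no bound on the
degree of the element (Lemma~\ref{lem:count}), and a weight that turns
it into quasinilpotence (Proposition~\ref{prop:quasinilpotent}). Dixon
and M\"uller \cite{DM} constructed a Banach algebra whose unit ball is
uniformly quasinilpotent but has positive joint spectral radius.
Question~\ref{qu:jsr} asks for a finite set.

Section~\ref{sec:nil} proves Theorem~\ref{thm:nil}.
Section~\ref{sec:local} proves Theorems~\ref{thm:local}
and~\ref{thm:radical}, and Section~\ref{sec:semisimple} proves
Theorem~\ref{thm:semisimple}. The proofs assume only textbook facts about
rings and Banach algebras.

\section{Graded nil algebras}\label{sec:nil}

We prove Theorem~\ref{thm:nil} by constructing an increasing sequence
of ideals, each of which handles one value of $K$. Every intermediate
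quotient retains a free algebra that accounts for its whole exponential
growth rate. This leaves room for the next step.

Let $F=k\langle x,y\rangle$, graded by word length. We write $|w|$ for
the length of a word $w$, and $F_{<L}$ for the span of the words of
length less than $L$.

\subsection{Truncation and completion}

On the truncation $F_{<L}$, left multiplication by a letter is defined
except on the words of length $L-1$. The following data prescribe the
missing values.

\begin{definition}[Block maps]\label{def:block}
A \emph{block map of length $L\ge1$} is a surjective linear map
$\lambda\colon F_L\to F_1$. Its \emph{extension} is the linear map
$\Lambda\colon F\to F$ that vanishes on $F_n$ when $L\nmid n$ and
satisfies $\Lambda(1)=1$ and
\[
 \Lambda(w_1\cdots w_m)=\lambda(w_1)\cdots\lambda(w_m)
\]
for all words $w_1,\dots,w_m$ of length $L$. Put
\[
 I(\lambda)=\{f\in F:\Lambda(ufv)=0\text{ for all }u,v\in F\}.
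\]
\end{definition}

We have $\Lambda(F_{Lm})=F_m$, and
\begin{equation}\label{eq:multiplicative}
 \Lambda(ufv)=\Lambda(u)\Lambda(f)\Lambda(v)
\end{equation}
whenever $u$ and $v$ are homogeneous of degrees divisible by $L$. The
subspace $\ker\Lambda$ is graded. Hence so is $I(\lambda)$, which is
the largest two-sided ideal contained in it.

\begin{lemma}[Completion]\label{lem:completion}
Let $\lambda$ be a block map of length $L$ and let $E$ be a left
$F$-module. Make $V=F_{<L}\otimes_kE$ an $F$-module by setting, for a
letter $\ell$, a word $w$ and $\eta\in E$,
\[
 \ell\cdot(w\otimes\eta)=
 \begin{cases}
 \ell w\otimes\eta,&|w|<L-1,\\
 1\otimes\lambda(\ell w)\eta,&|w|=L-1.
 \end{cases}
\]
Let $p\colon V\to E$ take the coefficient of the empty word. Then
\[
 p\bigl(f\cdot(1\otimes\eta)\bigr)=\Lambda(f)\eta
 \qquad(f\in F,\ \eta\in E).
\]
\end{lemma}

\begin{proof}
Since $F$ is free, the two operators define a module. Write a word as
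$wu$, with $|w|<L$ and $L$ dividing $|u|$. Induction on its length gives
$wu\cdot(1\otimes\eta)=w\otimes\Lambda(u)\eta$. Now apply $p$.
\end{proof}

For $E=F$, the module $V$ is generated by $1\otimes1$. Thus
$I(\lambda)$ is the annihilator of the quotient of $V$ by its largest
submodule contained in $\ker p$.

\begin{lemma}[Ideals of block maps]\label{lem:block}
Let $\lambda$ be a block map of length $L$, and put $B=F/I(\lambda)$.
\begin{enumerate}
\item $B_n\ne0$ for every $n$.
\item $\dim B_n\le4^{L+1}\,2^{n/L}$ for every $n$.
\item If $\mu$ is a block map of length $m$, then
$\lambda'=\mu\circ\Lambda|_{F_{Lm}}$ is a block map of length $Lm$, and
$I(\lambda)\subseteq I(\lambda')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $F_n\subseteq I(\lambda)$, then $F_{Ln}\subseteq I(\lambda)$.
This contradicts $\Lambda(F_{Ln})=F_n$.

(2) By~\eqref{eq:multiplicative}, an element $f\in F_n$ lies in
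$I(\lambda)$ if and only if $\Lambda(ufv)=0$ for all words $u,v$ of
length less than $L$ such that $L$ divides $|u|+n+|v|$. There are at most
$4^L$ such pairs. For each of them, the map $f\mapsto\Lambda(ufv)$ takes
values in a space $F_m$ with $m\le n/L+2$.

(3) The map $\lambda'$ is a composite of surjections. Its extension is
$\Lambda$ followed by the extension of $\mu$, so its kernel contains
$\ker\Lambda$.
\end{proof}

\subsection{The ideal generated by powers}

For a graded quotient $B$ of $F$ and an integer $M\ge1$, let $T_M(B)$ be
the two-sided ideal generated by the homogeneous components of all
$f^M$ with $f\in B_+$. In degrees proportional to $M$, this ideal is
exponentially small compared with any exponential bound for $B$.

\begin{lemma}[Counting powers]\label{lem:count}
Suppose that $\dim B_n\le C\rho^{-n}$ for all $n$, where $0<\rho<1$.
For every integer $R\ge1$ there is a constant $G$ such that
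\[
 \dim\bigl(T_M(B)\cap B_{RM}\bigr)\le G\rho^{M/2}\rho^{-RM}
 \qquad(M\ge1).
\]
\end{lemma}

\begin{proof}
Choose a basis $\mathcal B$ of $B$ consisting of homogeneous elements,
and let $\mathcal B_+$ be the set of its elements of positive degree.
For a finite multiset $\alpha$ of elements of $\mathcal B_+$, let
$\sigma_\alpha$ be the sum of the products corresponding to the distinct
orderings of $\alpha$. It lies in $B_{\deg\alpha}$, where $\deg\alpha$
is the sum of the degrees of the members of $\alpha$. For $f\in B_+$,
the power $f^M$ is a linear combination of elements $\sigma_\alpha$ with
$\alpha$ of cardinality $M$. Therefore
\[
 \dim\bigl(T_M(B)\cap B_n\bigr)\le\nu(n,M),
\]
where $\nu(n,M)$ counts the triples $(u,\alpha,v)$ with
$u,v\in\mathcal B$, with $\alpha$ of cardinality $M$, and with
$\deg u+\deg\alpha+\deg v=n$. These numbers have the generating function
\[
 \sum_{n,M\ge0}\nu(n,M)s^nt^M
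 =\Bigl(\sum_{u\in\mathcal B}s^{\deg u}\Bigr)^2
 \prod_{u\in\mathcal B_+}\frac1{1-ts^{\deg u}}.
\]
Take $s=\rho^{1+1/(2R)}$ and $t=\rho^{-1}$. Since $s<\rho$, the sum
$\sum_us^{\deg u}$ converges. Moreover $ts^{\deg u}\le ts<1$ for
$u\in\mathcal B_+$, so the product converges too. Let $G$ be the value
of the right-hand side. All terms on the left are nonnegative, so
\[
 \nu(RM,M)\le Gs^{-RM}t^{-M}=G\rho^{M/2}\rho^{-RM}.\qedhere
\]
\end{proof}

\subsection{Iterating the completion}

A new block map can now be chosen to kill the $M$-th powers lying inside
one block. Doubling the exponent takes care of the block boundaries.

\begin{proposition}[Refinement]\label{prop:refinement}
Let $\lambda$ be a block map and $K\ge1$ an integer. There are an
integer $N\ge1$ and a block map $\lambda'$ of length $KN$ such that
$I(\lambda)\subseteq I(\lambda')$ and
\[
 f^N\in I(\lambda')+F_{>KN}\qquad(f\in F_+).
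\]
\end{proposition}

\begin{proof}
Let $L$ be the length of $\lambda$. For a positive multiple $M$ of $L$,
put
\[
 N=2M,\qquad L'=KN,\qquad m=L'/L,\qquad W=T_M(F)\cap F_{L'}.
\]
By Lemma~\ref{lem:block}(2), we may apply Lemma~\ref{lem:count} to
$B=F/I(\lambda)$ with $\rho=2^{-1/L}$ and $R=2K$. The image of $W$ in
$B$ lies in $T_M(B)\cap B_{RM}$, and $\Lambda$ factors through $B$. Thus
\[
 \dim\Lambda(W)\le G\rho^{M/2}\,2^m.
\]
Fix $M$ so large that the right-hand side is at most $2^m-2$. Since
$\dim F_m=2^m$, there is a block map $\mu\colon F_m\to F_1$ that
vanishes on $\Lambda(W)$. Put $\lambda'=\mu\circ\Lambda|_{F_{L'}}$ and
let $\Lambda'$ be its extension. Then $\lambda'(W)=0$, and
$I(\lambda)\subseteq I(\lambda')$ by Lemma~\ref{lem:block}(3).

Let $f\in F_+$. Modulo $F_{>L'}$, the element $f^N=f^Mf^M$ is a sum of
products $c_1c_2$, where $c_1,c_2$ are homogeneous components of $f^M$
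of positive degrees $d_1,d_2$ with $d_1+d_2\le L'$. We show that
$c_1c_2\in I(\lambda')$.

Let $u,v$ be words such that $n=|u|+d_1+d_2+|v|$ is divisible by $L'$.
The open interval $(|u|,|u|+d_1+d_2)$ contains at most one multiple of
$L'$. Hence at least one of the two intervals
\[
 (|u|,\ |u|+d_1),\qquad(|u|+d_1,\ |u|+d_1+d_2)
\]
contains no multiple of $L'$. That interval lies in $[qL',(q+1)L']$ for
an integer $q$ with $0\le q<n/L'$. The corresponding factor $c_i$
belongs to the ideal $T_M(F)$. Expanding the other factor into words, we
obtain
\[
 uc_1c_2v\in F_{qL'}\,W\,F_{n-(q+1)L'}.
\]
By~\eqref{eq:multiplicative}, $\Lambda'$ vanishes on this space. Thus
$c_1c_2\in I(\lambda')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
Start with the identity map of $F_1$ and apply
Proposition~\ref{prop:refinement} successively with $K=4^j$,
$j=1,2,\dots$. This gives integers $N_j$ and block maps $\lambda_j$ of
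lengths $L_j=4^jN_j$. The ideals $I_j=I(\lambda_j)$ increase with $j$,
and
\begin{equation}\label{eq:powers}
 f^{N_j}\in I_j+F_{>L_j}\qquad(f\in F_+,\ j\ge1).
\end{equation}
Put $I=\bigcup_jI_j$ and $B=F/I$. By Lemma~\ref{lem:block}(1), the
spaces $I_j\cap F_n$ form a chain of proper subspaces of the
finite-dimensional space $F_n$. Their union is proper, so $B_n\ne0$.
Given $K$, take $N=N_j$ with $4^j\ge K$.
\end{proof}

\section{A local Banach algebra}\label{sec:local}

We now complete $B$ with respect to a weight and prove
Theorems~\ref{thm:local} and~\ref{thm:radical}. The weight has one
bounded factor for each step of the construction. Removing that factor
gives an equivalent norm, in which~\eqref{eq:powers} bounds the spectral
radius.

Carry out the construction of Section~\ref{sec:nil} over $\mathbb R$
and extend scalars to $\mathbb C$. From now on, $F$, $\lambda_j$, $I_j$,
$I$ and $B$ denote the resulting complex objects. We still have
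$I_j=I(\lambda_j)$ and $B_n\ne0$. Property~\eqref{eq:powers} also
persists: the class of $f^{N_j}$ in $F/(I_j+F_{>L_j})$ is a polynomial
function of the coefficients of $f$, and it vanishes when they are real.

\subsection{Weighted free algebras}

For $n\ge0$ and $j\ge1$, put
\[
 \varphi_j(n)=2^{-j}\min\{n,L_j\},\qquad
 \omega(n)=\exp\sum_{i\ge1}\varphi_i(n),\qquad
 \omega_j(n)=\exp\sum_{i\ne j}\varphi_i(n).
\]
The sums converge. Each $\varphi_j$ is nonnegative, nondecreasing and
subadditive. Hence $\omega$ and $\omega_j$ are nondecreasing and
submultiplicative, and take the value $1$ at $0$. Furthermore,
\begin{equation}\label{eq:equivalent}
 \omega_j\le\omega\le C_j\omega_j,\qquad C_j=\exp(2^{-j}L_j).
\end{equation}

\begin{definition}[Weighted free algebras]
For $g=2,3$, consider formal power series in the noncommuting letters
$x,y$ or $x,y,z$, respectively. Write $f_n$ for the component of degree
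$n$ of a series $f$, and $\|f_n\|_2$ for the Euclidean norm of its
coefficients. Let $\cF_g$ be the separable Hilbert space of series with
\[
 \|f\|^2=\sum_{n\ge0}(n+1)^2\omega(n)^2\|f_n\|_2^2<\infty,
\]
and let $\fm_g$ be the subspace of series with zero constant term.
\end{definition}

We also use the norm $\|f\|_\omega=\sum_n\omega(n)\|f_n\|_2$. It is
submultiplicative, because $\|uv\|_2=\|u\|_2\|v\|_2$ for homogeneous
$u,v$. The Cauchy--Schwarz inequality gives $\|f\|_\omega\le2\|f\|$.

\begin{lemma}[Basic properties]\label{lem:weighted}
The space $\cF_g$ is an algebra, and
\begin{equation}\label{eq:product}
 \|fh\|\le\|f\|\,\|h\|_\omega+\|f\|_\omega\|h\|\le4\|f\|\,\|h\|.
\end{equation}
It has the following properties.
\begin{enumerate}
\item The letters generate $\fm_g$ both as a left and as a right ideal.
\item For every proper closed two-sided ideal $J$, left multiplication
identifies $\cF_g/J$, up to equivalence of norms, with a norm-closed
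unital algebra of operators on the Hilbert space $\cF_g/J$.
\item Any assignment to the letters of operators of norm at most
$1/(2g)$ on a Banach space extends to a continuous representation of
$\cF_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
 (n+1)\omega(n)\|(fh)_n\|_2\le
 \sum_{i+j=n}\bigl((i+1)+(j+1)\bigr)\,\omega(i)\|f_i\|_2\,\omega(j)\|h_j\|_2.
\]
Young's inequality for the convolution of an $\ell^2$ sequence with an
$\ell^1$ sequence gives~\eqref{eq:product}.

(1) Sorting words by their last letter writes $f\in\fm_g$ as
$\sum_\ell f^{(\ell)}\ell$, where
$\|f^{(\ell)}_n\|_2\le\|f_{n+1}\|_2$. The weight $(n+1)\omega(n)$ is
nondecreasing, so $f^{(\ell)}\in\cF_g$. For the right ideal, sort by the
first letter.

(2) Let $L_f$ be left multiplication by $f\in\cF_g/J$. In the quotient
norm, $\|1\|\le1$ and~\eqref{eq:product} give
$\|f\|\le\|L_f\|\le4\|f\|$.

(3) Let $\pi$ be the induced representation of the polynomials. Then
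$\sum_w\|\pi(w)\|\le2$, where $w$ runs over all words. Every coefficient
of $f$ has modulus at most $\|f\|$, so $\|\pi(f)\|\le2\|f\|$. Since
the polynomials are dense, $\pi$ extends.
\end{proof}

\subsection{Quasinilpotence}

Let $\overline I$ be the closure of $I$ in $\cF_2$, and put
\[
 A=\cF_2/\overline I,\qquad\fm=\fm_2/\overline I.
\]
Let $a,b\in\fm$ be the images of $x,y$. Since $I$ is graded,
$\overline I$ consists of the series whose components all lie in $I$.
Give $B_n$ the quotient norm of $(F_n,\|\cdot\|_2)$, again denoted by
$\|\cdot\|_2$. Then $A$ consists of the series $\sum_nf_n$ with
$f_n\in B_n$ and $\|f\|<\infty$, where $\|f\|$ is given by the same
formula as before. Define $\|f\|_\omega$ on $A$ by the same formula too.
Homogeneous elements of $B$ satisfy $\|uv\|_2\le\|u\|_2\|v\|_2$. Hence
$\|\cdot\|_\omega$ is submultiplicative on $A$, and~\eqref{eq:product}
holds in $A$.

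\begin{proposition}[The radical]\label{prop:quasinilpotent}
Every element of $\fm$ is quasinilpotent in $A$.
\end{proposition}

\begin{proof}
For $h\in A$, induction and~\eqref{eq:product} give
$\|h^q\|\le q\|h\|\,\|h\|_\omega^{q-1}$. Therefore
\begin{equation}\label{eq:radius}
 r(h)\le\|h\|_\omega\qquad(h\in A).
\end{equation}

Fix $f\in\fm$ and $j\ge1$, and write $N=N_j$ and $L=L_j=4^jN$. The
formula $\|h\|_{\omega_j}=\sum_n\omega_j(n)\|h_n\|_2$ defines a
submultiplicative norm on $A$. The components of $f^N$ of degree at most
$L$ depend only on $f_1+\dots+f_L\in B_+$, so they vanish
by~\eqref{eq:powers}. Consequently,
\[
 \|f^N\|_{\omega_j}\le
 \sum_{n_1+\dots+n_N>L}\ \prod_{i=1}^N\omega_j(n_i)\|f_{n_i}\|_2.
\]
If $n_1+\dots+n_N>L$, then $\sum_i\min\{n_i,L\}\ge L$, and so
$\sum_i\varphi_j(n_i)\ge2^{-j}L=2^jN$. Since
$\omega_j=\omega e^{-\varphi_j}$, it follows that
\[
 \|f^N\|_{\omega_j}\le\exp(-2^jN)\,\|f\|_\omega^N.
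\]
For every $q\ge1$, inequalities~\eqref{eq:radius}
and~\eqref{eq:equivalent} now give
\[
 r(f)^{Nq}\le\|f^{Nq}\|_\omega\le C_j\|f^N\|_{\omega_j}^q
 \le C_j\bigl(\exp(-2^j)\,\|f\|_\omega\bigr)^{Nq}.
\]
Taking roots and letting $q\to\infty$ yields
$r(f)\le\exp(-2^j)\|f\|_\omega$. As $j$ was arbitrary, $r(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The algebra $A$ contains $B$, so it is infinite-dimensional. Every
element outside $\fm$ is a nonzero scalar multiple of some $1-f$ with
$f\in\fm$, and is invertible by Proposition~\ref{prop:quasinilpotent}.
Thus $A$ is local with maximal ideal $\fm$. The remaining assertions
follow from Lemma~\ref{lem:weighted}(1) and~(2).
\end{proof}

\subsection{Joint spectral radius and tensor products}

\begin{proof}[Proof of Theorem~\ref{thm:radical}]
Let $\fm$ act by left multiplication on the Hilbert space $H=A$. By
Lemma~\ref{lem:weighted}(2) and Proposition~\ref{prop:quasinilpotent},
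it is a norm-closed algebra of quasinilpotent operators.

Fix $n\ge1$. The proper subspace $I\cap F_n$ of $F_n$ is defined over
$\mathbb R$. Hence there is a linear functional $\theta$ on $F_n$ that
vanishes on $I\cap F_n$, takes real values on words, and satisfies
\[
 \sum_{|w|=n}\theta(w)^2=1.
\]
Applying it to components of degree $n$ gives a functional $\theta$ on
$A$. It has norm at most $1$ for the Hilbert norm, and hence also for
the operator norm.

(1) Some word $w$ of length $n$ satisfies $|\theta(w)|\ge2^{-n/2}$. The
corresponding product of $a$ and $b$ has operator norm at least
$2^{-n/2}$. Take $n$-th roots and let $n\to\infty$.

(2) Put $t=a\otimes a+b\otimes b$. Then
$t^n=\sum_{|w|=n}w(a,b)\otimes w(a,b)$, so
$(\theta\otimes\theta)(t^n)=1$. Thus $t^n$ has projective norm at least
$1$. The same equality shows that the vector
$t^n(1\otimes1)\in H\otimes H$ has norm at least $1$, while
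$1\otimes1$ is a unit vector. Both estimates hold for every $n$.
\end{proof}

\begin{remark}[Positive joint spectral radius is necessary]
\label{rem:necessary}
Let $A'$ be a unital Banach algebra with
$A'=\mathbb C1+A'a_1+\dots+A'a_g$. By the open mapping theorem, there is
a constant $C$ such that every $f\in A'$ can be written as
$c1+\sum_if_ia_i$ with $\sum_i\|f_i\|\le C\|f\|$. After $n$ iterations,
$f$ lies within distance
\[
 C^n\|f\|\max_{|w|=n}\|w(a_1,\dots,a_g)\|
\]
of the span of the products of length less than $n$. If
$r(\{a_1,\dots,a_g\})=0$, this is at most $\|f\|/2$ for large $n$, and
Riesz's lemma makes $A'$ finite-dimensional. So every local
counterexample for Question~\ref{qu:DZ} also answers
Question~\ref{qu:jsr}. In particular, its maximal ideal cannot be
generated by one element.
\end{remark}

\section{Semisimple Banach algebras}\label{sec:semisimple}

To prove Theorem~\ref{thm:semisimple}, we construct algebras that have
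enough simple modules to be semisimple. All these modules, apart from the
one-dimensional module of $A$, will be projective. We use two facts.

First, if $\fn$ is a left ideal of a unital ring and the quotient by
$\fn$ is projective, then $\fn$ is a direct summand and is generated by
an idempotent. Second, the annihilator of a simple module over a Banach
algebra is closed. By Theorem~\ref{thm:local}, this gives:
\begin{equation}\label{eq:trivial}
 \text{a simple $\cF_2$-module killed by $I$ has annihilator $\fm_2$.}
\end{equation}
Both facts hold on the right as well.

\subsection{A primitive algebra}

As in \cite[Lemma~5.7]{Cimpric}, we make a cyclic module irreducible by
adjoining a rank-one operator whose range is spanned by the generator.

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}(1)]
\emph{The representation.} Choose a continuous linear functional $\psi$
on $A$ with $\psi(1)=1$ and $\psi(B_n)\ne0$ for all $n$. For instance,
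take the inner product with a vector of $A$ whose constant term is $1$
and whose components are all nonzero. Put
\[
 X=A/\{f\in A:\psi(Af)=0\},
\]
and let $\xi\in X$ be the class of $1$. This is a Hilbert space on which
$A$ acts continuously, and $\psi$ descends to it. It is
infinite-dimensional. Otherwise $\fm$ would act as an algebra of
nilpotent matrices, and such an algebra is nilpotent; this would give
$\psi(B_n)=0$ for large $n$.

Define a rank-one idempotent $e$ on $X$ by $e\eta=\psi(\eta)\xi$. For
small $c>0$, Lemma~\ref{lem:weighted}(3) gives a continuous
representation $\pi$ of $\cF_3$ on $X$ with
\[
 \pi(x)\eta=ca\eta,\qquad\pi(y)\eta=cb\eta,\qquad\pi(z)\eta=ce\eta.
\]
Since $I$ is graded, $\pi(I)=0$. Put $P=\cF_3/\ker\pi$. It is a
norm-closed operator algebra by Lemma~\ref{lem:weighted}(2). As an
abstract algebra we identify it with $\pi(\cF_3)$, so that $e\in P$ and
$ePe=\mathbb Ce$.

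\emph{Primitivity.} The module $P\xi$ contains $B\xi$, which is dense in
$X$. It is therefore faithful and infinite-dimensional. Let
$0\ne\eta\in P\xi$. By the definition of $X$ we have $\psi(A\eta)\ne0$.
By density, $\psi(\pi(w)\eta)\ne0$ for some word $w$ in $x,y$. Then
$e\pi(w)\eta$ is a nonzero multiple of $\xi$. Thus $P\xi$ is simple, and
$P$ is primitive and infinite-dimensional. Since $P$ is semiprime and
$ePe$ is a field, $Pe$ and $eP$ are minimal one-sided ideals
\cite[(21.16)]{Lam}.

\emph{Maximal one-sided ideals.} Let $\fn$ be a maximal left ideal and
put $S=P/\fn$. If $eS\ne0$, there is a nonzero homomorphism $Pe\to S$,
which is an isomorphism. Then $S$ is projective and $\fn$ is principal.

If $eS=0$, the annihilator of $S$ in $\cF_3$ is a closed ideal
containing $z$ and $I$. The quotient of $\cF_3$ by the closed span of
the words involving $z$ is $\cF_2$. By~\eqref{eq:trivial}, the
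annihilator is therefore $\fm_3$. This ideal has codimension one, so its
image in $P$ is $\fn$. By Lemma~\ref{lem:weighted}(1), $\fn$ is
generated by three elements. Maximal right ideals are treated in the same
way, using $eP$.
\end{proof}

\subsection{Finite-dimensional simple modules}

Each ideal $I_j$, unlike their union, annihilates a finite-dimensional
simple module on which the letters do not both act as zero.

\begin{lemma}[Scalar completion]\label{lem:scalar}
For every $j\ge1$ there is a closed two-sided ideal $J_j\ne\fm_2$ of
$\cF_2$ such that $I_j\subseteq J_j$ and $\cF_2/J_j$ is a full matrix
algebra over $\mathbb C$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:completion} to $\lambda_j$ and to $E=\mathbb C$,
with $x$ and $y$ acting as $1$. The resulting module $V$ is
finite-dimensional and is generated by $v=1\otimes1$. We have
$I_jV=I_jv\subseteq\ker p$ and $p(v)=1$. Hence $V/I_jV$ has a simple
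quotient $S$. Choose $h\in F_{L_j}$ with $\lambda_j(h)=x$. Then $hv=v$,
so $F_+S\ne0$.

Multiply the actions of $x$ and $y$ on $S$ by a common small positive
number. The module remains simple, $F_+$ still acts nontrivially, and
the graded ideal $I_j$ still acts as zero. By
Lemma~\ref{lem:weighted}(3), the action extends to a continuous
homomorphism $\cF_2\to\End_{\mathbb C}(S)$. It is surjective by
Burnside's theorem. Let $J_j$ be its kernel.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}(2)]
Put $J=\bigcap_jJ_j$ and $Q=\cF_2/J$. This is a subdirect product of
full matrix algebras, and a norm-closed operator algebra by
Lemma~\ref{lem:weighted}(2). Let $\overline{I_k}$ denote the closure of
$I_k$ in $\cF_2$. It is a two-sided ideal contained in $J_i$ for all
$i\ge k$.

\emph{Each matrix algebra is a direct factor.} Fix $j$. Since
$J_j\ne\fm_2$, statement~\eqref{eq:trivial} gives an index $k$ with
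$I_k\not\subseteq J_j$. Thus $J_i\ne J_j$ for all $i\ge k$. In
particular, the sequence $(J_i)$ contains infinitely many distinct
maximal ideals, and $Q$ is infinite-dimensional.

Let $J'$ be the intersection of the ideals $J_i$ different from $J_j$.
It contains the product of $\overline{I_k}$ with those $J_i$ for which
$i<k$ and $J_i\ne J_j$. No factor of this product lies in the prime
ideal $J_j$, so $J'\not\subseteq J_j$. Hence $J'+J_j=\cF_2$, and
\[
 Q\cong\cF_2/J_j\times\cF_2/J'.
\]
The simple left and right modules of $\cF_2/J_j$ are therefore
projective over $Q$.

\emph{Maximal one-sided ideals.} Let $\fn$ be a maximal left or right
ideal of $Q$, and let $\fp$ be the annihilator of $Q/\fn$ in $\cF_2$.
If $\fp=J_j$ for some $j$, then $Q/\fn$ is finite-dimensional and
projective, so $\fn$ is principal. Otherwise $\fp$ contains none of the
maximal ideals $J_j$. For every $k$ we have
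\[
 J_1\cdots J_{k-1}\,\overline{I_k}\subseteq J\subseteq\fp.
\]
Since $\fp$ is prime, it contains every $I_k$, and hence $I$.
By~\eqref{eq:trivial}, $\fp=\fm_2$. Thus $\fn$ is the image of $\fm_2$.
It has codimension one and is generated by two elements, by
Lemma~\ref{lem:weighted}(1).
\end{proof}

\end{document}
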